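# The two-dimensional Fermi liquid under the optimal asymmetry condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feldman, Knörrer and Trubowitz proved convergence of renormalized perturbation theory at zero temperature for two-dimensional fermions with a smooth, strongly asymmetric Fermi curve and a short-range interaction. We replace strong asymmetry by the finiteness of one geometric integral. This condition is also necessary for the four-point function to stay bounded. The dispersion relation need only be $C^2$, and the potential may decay like $|\mathbf x|^{-2-\epsilon}$. One counterterm works at all low temperatures, and the thermal Green's functions converge to the zero-temperature ones.

## 1. Results

### 1.1 The model

Write $k=(k_0,\mathbf k)$ and $x=(x_0,\mathbf x)$ for points of $\mathbb R\times\mathbb R^2$. Let $e\in C^2(\mathbb R^2)$ be real, and put $E(k)=ik_0-e(\mathbf k)$. Let $\Theta\in C_c^2(\mathbb R^2)$, $0\le\Theta\le1$, be an ultraviolet cutoff. Spatial momenta are restricted to $\operatorname{supp}\Theta$.

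We assume that the Fermi curve $\mathcal F=\{e=0\}$ is a simple closed curve with nowhere vanishing curvature, that $\nabla e\ne0$ on it, and that $\Theta=1$ near it.

Fix $\nu\in C_c^\infty((-1,1)^2)$ with $0\le\nu\le1$ and $\nu=1$ near $0$. The covariance with infrared cutoff $\tau>0$ is
$$C_\tau(k)=\frac{\Theta(\mathbf k)-\nu(k_0/\tau,e(\mathbf k)/\tau)}{E(k)}.$$
At temperature $T>0$, frequencies are restricted to $\pi T(2\mathbb Z+1)$. The cutoff then has no effect if $\tau\le T$. It therefore suffices to treat $0\le T\le\tau$, and $\tau=T$ is the thermal model without cutoff.

Fix any $\eta\in(0,\frac13]$ and set
$$w_\Lambda(x_1,\dots,x_n)=\big(1+\Lambda\max|x_{a,0}-x_{b,0}|\big)^{1+\eta}\big(1+\Lambda\max|\mathbf x_a-\mathbf x_b|\big)^{\eta}.$$
An interaction $V$ is a quartic form in Grassmann fields $\psi,\bar\psi$ of spin $\frac12$. It is translation invariant, charge conserving and $SU(2)$ invariant. Its kernel is a complex measure, and $\|V\|=\int_{x_1=0}w_1\,|V|$, summed over spins. We call $V$ real if reversing all frequencies conjugates its Fourier transform.

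We write $\bar\psi\sigma\psi$ for the quadratic form with symbol $\sigma$. Signs are chosen so that $e^{\bar\psi\sigma\psi}d\mu_C\propto d\mu_{C/(1-\sigma C)}$. Given a counterterm $\delta e(\mathbf k;V)$, let $S_{T,\tau}(y_1,\dots,y_n)$ be the normalized moments of
$$e^{V-\bar\psi\,\delta e\,\psi}\,d\mu_{C_\tau}.$$
The connected Green's functions are polynomials in these moments. Let $A_\tau$ be the amputated connected four-point function at $T=0$, with external momenta in $\{0\}\times\mathcal F$.

As in [1], these objects are formal power series in $V$ in infinite volume, with absolutely convergent Feynman integrals as coefficients. We call such a series *analytic* if it is the Taylor series of an analytic function.

### 1.2 Previous results

Feldman, Knörrer and Trubowitz [1, Theorem I.4] construct an analytic counterterm for which the Green's functions at $T=0$ are analytic on a fixed ball and converge uniformly as $\tau\to0$. They also prove that the momentum distribution jumps across $\mathcal F$. The construction occupies eleven papers.

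They require many derivatives of $e$ and many moments of $V$. They also require *strong asymmetry*: there is $n_0$ such that, at every antipodal pair of points, the graphs of $\mathcal F$ over the two tangent lines differ in some derivative of order at most $n_0$. I know of no later weakening of these hypotheses at $T=0$.

For symmetric curves, convergence for $\|V\|\log(1/T)\le c$ is due to Disertori and Rivasseau [3] and to Benfatto, Giuliani and Mastropietro [4, 5]. Wang [6] treats sector counting for $C^2$ curves, without constructing a model.

### 1.3 New results

Define
$$\Pi(T)=1+\sup_{\mathbf q\in\mathbb R^2}\int_{\mathcal F}\log_+\frac1{T+\operatorname{dist}(\mathbf q-\mathbf k,\mathcal F)}\,ds(\mathbf k).$$

**Theorem 1.** There are $c,C,\tau_0>0$ with the following property. Let $T_*\in[0,\tau_0]$ satisfy $\Pi(T_*)<\infty$, and let $\mathcal B=\{\|V\|<c/\Pi(T_*)\}$. There is an analytic map $V\mapsto\delta e$ from $\mathcal B$ to the Fourier transforms of $L^1(\mathbb R^2)$. It vanishes at $V=0$, is supported where $\Theta=1$, is real for real $V$, and satisfies:

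**(a)** For $\tau>0$ with $T_*\le\tau\le\tau_0$, and $0\le T\le\tau$, the series $S_{T,\tau}$ and $A_\tau$ are analytic on $\mathcal B$, with
$$|S_{T,\tau}(y_1,\dots,y_n)|\le C^n,\qquad |A_\tau|\le C\|V\|.$$

If $\Pi(0)<\infty$ and $T_*=0$, the following also hold.

**(b)** There are functions $S$, analytic on $\mathcal B$, such that
$$|S_{0,\tau}(y)-S(y)|\le C^n\tau^{1/3},\qquad |S_{T,\tau}(y)-S(y)|\le C^nw_1(y)\,\tau^{1/3}.$$

**(c)** There is a continuous function $Z$ on $\mathcal F$, with $|Z-1|\le\frac12$, such that the limiting two-point function satisfies
$$\hat S(k)=\frac{1+O(|E(k)|^{\eta/2})}{Z(\pi\mathbf k)\,E(k)}\qquad\text{as }E(k)\to0.$$
Here $\pi$ is radial projection onto $\mathcal F$ from an interior point. The momentum distribution is continuous off $\mathcal F$ and jumps by $1/Z$ across it.

**Theorem 2.** Let $V=\lambda\int\bar\psi_\uparrow\psi_\uparrow\bar\psi_\downarrow\psi_\downarrow$, with any counterterm of order $\lambda$. The coefficient of $\lambda^2$ in $A_\tau$ has supremum at least $c\,\Pi(\tau)-C$.

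By Cauchy's estimate, the four-point functions are therefore analytic and bounded on a ball, uniformly in $\tau$, **if and only if** $\Pi(0)<\infty$. The radius $c/\Pi(T_*)$ in (a) also has the optimal order.

Strong asymmetry implies $\Pi(0)<\infty$, but not conversely, even for smooth curves (Section 7). So Theorem 1 strictly extends [1, Theorem I.4]. It also adds positive temperatures and interactions with dipolar tails $|\mathbf x|^{-3}$. The convergence exponent $\frac13$ improves the exponent below $\frac18$ given by the proof in [1, §VIII]. Since $\Pi(T)\le C\log(1/T)$ always, (a) also gives a convergence domain of the form found in [3, 4].

We keep the counterterm and the convexity assumption of [1]. The inversion problem is not addressed.

### 1.4 Method

We borrow sectors from [7], the Wick-ordered flow equation from [8], the gain from overlapping loops from [9, 1], and subtraction at $k_0=0$ from [1, 4]. Lemma 1(ii) is a bounded-overlap argument in the manner of Córdoba [12].

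Two devices shorten the proof. Sector sums are measured in an injective tensor norm on $\ell^2$. The scale decomposition is designed so that the leading static particle–hole bubble vanishes at every scale, which replaces the ladder resummation of [2].

The only results imported from constructive field theory are the fermionic tree formula and one determinant bound. Both are stated in Section 3.

## 2. Sectors and norms

Put $\delta=\eta/2$. Fix a large integer $N_0$ and then a large integer $K$. Set
$$N_j=N_0K^j,\qquad\Lambda_j=N_j^{-2},\qquad\Omega_j=\{|k_0|\le\Lambda_j,\ |e|\le\Lambda_j\}.$$
Constants $C_0$ are independent of $K$, while constants $C$ may depend on $K$. Neither depends on $j$, which we often omit.

Let $\vartheta$ be the polar angle about the center of $\pi$. For $s\in\mathbb Z_N$, the *sector* $s$ is
$$\{k\in\Omega:\ N\vartheta/2\pi\in[s-1,s+2]\}.$$
It contains its $K$ *children* $Ks,\dots,Ks+K-1$ at the next scale. Let $\xi_s(\vartheta)$ be a subordinate partition of unity, smooth on the scale $1/N$.

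*Sector coordinates* measure $k_0$ and the normal component of $\mathbf k$ in units of $\Lambda$, and the tangential component in units of $1/N$. In these coordinates $e/\Lambda$ and $\xi_s$ are bounded in $C^2$ on bounded sets.

Suppose that, in sector coordinates, $f$ has bounded support and bounded mixed derivatives of order at most two in $k_0$ and at most two in $\mathbf k$. Cauchy–Schwarz and Plancherel give
$$\int w_\Lambda|\check f|\le C_0.\tag{1}$$

### 2.1 Norms

For a function $f$ on $\Omega$, put
$$\|f\|=\max_s\,\inf\Big\{\int w_\Lambda|\mu|:\ \hat\mu=f\text{ on }s\Big\}.$$
This is a Banach algebra norm, and $\|E\|\le C_0\Lambda$.

Let $W_n$ be an antisymmetric, translation invariant kernel with $n$ legs. A *representative* on $s_1\times\dots\times s_n$ is a kernel $\mu$ with the same Fourier transform there. Let $|W_n|(s_1,\dots,s_n)$ be the infimum of $\int_{x_1=0}w_\Lambda|\mu|$ over representatives, summed over spin and charge labels.

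This quantity does not increase on passing to children. It vanishes unless the tuple is *admissible*, meaning compatible with momentum conservation for some neutral choice of charges.

For a nonnegative tensor $A$, put
$$[A]=\sup\Big\{\sum_sA(s_1,\dots,s_n)\prod_ia_i(s_i):\ a_i\ge0,\ \|a_i\|_{\ell^2}\le1\Big\}.$$
Then $\max A\le[A]$ and $\sum A\le N^{n/2}[A]$. By Cauchy–Schwarz, contracting one index of $A$ with one index of $B$ gives a tensor of norm at most $[A][B]$.

For $W=\sum_{n\ge1}W_n$, define
$$\|W\|_{j,r}=\sum_nr^n\Lambda_j^{n/2-2}\,[\,|W_n|\,].$$
In particular $\|\bar\psi\sigma\psi\|_{j,1}$ is comparable to $\Lambda_j^{-1}\|\sigma\|_j$.

An *observable* is an even functional whose kernels are finite measures in all variables. Its norm is defined in the same way, integrating over all variables and replacing $\Lambda^{n/2-2}$ by $\Lambda^{n/2}$. We keep constant terms in observables and discard them in interactions.

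A superscript $\circ$ on a norm means that $w_\Lambda$ is replaced by $1$. At $T>0$, representatives need agree only at Matsubara frequencies.

### 2.2 Geometry

We use the following sublevel estimate.

**(L)** Let $\mathcal F'$ be a translate of $\mathcal F$ or $-\mathcal F$, and let $c>0$. Consider the points of $\mathcal F$ within distance $r$ of a point of $\mathcal F'$ whose outward normal differs from theirs by at least $c$. They form a set of length $O_c(r^{1/2})$.

Indeed, locally the curves are either uniformly transversal or are graphs whose second derivatives have opposite signs.

**Lemma 1.**

1. In an admissible $n$-tuple, any $n-1$ sectors determine the last up to $C_02^n$ choices. The same holds for any prescribed total momentum.
2. The indicator of admissible quadruples has $[\,\cdot\,]\le C_0$.
3. Fix $s_1,s_2$. Consider the pairs $(s_3,s_4)$ for which $k_1-k_2=k_4-k_3$ is solvable with $k_i\in s_i$. Either there are at most $C_0N^{1/2}$ of them, or they all satisfy $\operatorname{dist}(s_3,s_4)\le C_0/N$.
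4. For any six sectors, the indicator of admissible tuples of their children has $[\,\cdot\,]\le C_0K^{2-1/28}$.

We refer to these statements as (i)–(iv).

*Proof.* Part (i) holds because sectors have diameter $O(1/N)$.

(ii) After relabeling, an admissible quadruple contains points $p_i\in\mathcal F$ with
$$p_1-p_3=p_4-p_2+O(N^{-2}),\qquad|p_1-p_3|\le|p_1-p_4|.$$
If $|p_1-p_3|\le1/N$, then $s_1,s_3$ are within $O(1)$ steps of each other, and so are $s_2,s_4$. These quadruples contribute $O(1)$ by Cauchy–Schwarz.

Otherwise the two chords have the same length and direction up to $O(1/N)$. Both are uniformly far from antipodal. If not, a limit as $N\to\infty$ would give an antipodal chord with $p_1-p_3=p_4-p_2$. An antipodal chord is the only chord with its vector, so $p_1=p_4$, contradicting the inequality above.

Parametrize $\mathcal F$ as $\gamma(\alpha)$ by the normal angle, with radius of curvature $R(\alpha)$. Let $\Psi(\alpha,\beta)$ be the length and direction of $\gamma(\alpha)-\gamma(\beta)$, on the strip $0\le\alpha-\beta\le\pi-c$. Off the diagonal its Jacobian is
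$$\frac{R(\alpha)R(\beta)\sin(\alpha-\beta)}{|\gamma(\alpha)-\gamma(\beta)|}\ne0.$$
At the diagonal its derivative extends continuously, with rows $(R,-R)$ and $(\frac12,\frac12)$. Thus $\Psi$ is bi-Lipschitz on each of finitely many pieces.

Each of the pairs $(s_1,s_3)$ and $(s_4,s_2)$ therefore determines the other up to $O(1)$ choices. Cauchy–Schwarz proves (ii).

(iii) If $\operatorname{dist}(s_1,s_2)\le C_0/N$, the second alternative holds. If this distance lies between $C_0/N$ and a small constant, the argument with $\Psi$ gives $O(1)$ pairs. For larger distances, apply (L) with $r=C_0/N$.

(iv) Fix the charges. We first show that there are $O(K^{19/4})$ admissible tuples of children.

Put $l=1/N$, $l'=l/K$ and $\rho=K^{-1/4}$. Let $\phi$ be $l$ plus the largest angle between the tangent lines at the six parent centers. Say this angle is attained by legs 1 and 2. Divide the children of $s_1$ and of $s_2$ into $O(1/\rho)$ consecutive blocks of length about $\rho l$. Call two blocks *close* if some tangent lines over them make an angle at most $\rho\phi$.

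Close pairs exist only if $\phi=O(l)$, and then each block is close to $O(1)$ others. By (i), they account for $O(\rho K^5)$ tuples.

Now fix a pair of blocks that is not close, and fix the other four children. All tangent lines are within $O(\phi)$ of a common axis. Two solutions therefore differ by chords $v_1,v_2$ in the two blocks, with $v_1\pm v_2$ in a box of size $O(l')\times O(\phi l')$ along that axis. Taking the wedge product with the direction of $v_2$ gives $\rho\phi|v_1|=O(\phi l')$. There are thus $O(1/\rho)$ solutions. The total count is $O(\rho K^5+\rho^{-3}K^4)=O(K^{19/4})$.

Split each test vector at the height $K^{-1/2+1/28}$. Its large part has $\ell^1$ norm at most $K^{1/2-1/28}$. For a term containing a large part, use $\ell^1$ norms on that leg and three others, and use (i) with Cauchy–Schwarz on the last two. This gives $O(K^{2-1/28})$. The remaining term is $O(K^{19/4}K^{-3+6/28})=O(K^{2-1/28})$. ∎

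**Lemma 2.** For $n\ge2$ and fixed $h\ge1$,
$$\|W_n\|_{j+1,h}\le C_0(2h)^nK^{3-n/2}\|W_n\|_{j,1},\qquad\|W_6\|_{j+1,h}\le C_0h^6K^{-1/28}\|W_6\|_{j,1}.$$
For observables the factor is $h^nK^{-n/2}$.

*Proof.* Replace each test vector by the vector of its $\ell^2$ norms over families of children. This costs the norm of the indicator of admissible children. That norm is at most $K^{n/2}$ trivially, at most $C_02^nK^{(n-2)/2}$ by (i), and is bounded by (iv) when $n=6$. The power of $\Lambda$ contributes $K^{4-n}$, or $K^{-n}$ for observables. ∎

## 3. Integrating one scale

### 3.1 A cutoff with no static bubble

**Lemma 3.** There are $c_0>0$ and a function $d$ supported in $(-1,1)^2$ with the following properties. It is $C^6$ away from $0$, equals $1/(iu-v)$ on $[-c_0,c_0]^2$, satisfies $\overline{d(u,v)}=d(-u,v)$, and obeys
$$\iint d(u,v)\,d(u,v+y)\,du\,dv=0\qquad(y\ne0).\tag{2}$$

*Proof.* Let $\varphi$ be a smooth even function, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Put
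$$d_0=\frac{\varphi(u)\varphi(v)}{iu-v},\qquad d_1=\frac{\varphi(u)(1-\varphi(v))}{iu-v}.$$
Let $b(y)$ be the integral in (2) for $d_0$. It is real, even and compactly supported.

The integral for $d_0+d_1$ vanishes, since both poles in $v$ lie in the same half-plane. Also $d_0\in L^1$, and all $v$-derivatives of $d_1$ lie in $L^2\cap L^\infty$. Hence $b$ extends smoothly to $y=0$.

The function $f=\varphi(y)|y|^7/(2\cdot7!)$ satisfies $f^{(8)}=\delta_0+f_1$ with $f_1\in C_c^\infty$. Thus $b=b^{(8)}*f-b*f_1$. By polarization,
$$-b=\sum_{i=1}^4\epsilon_i\,h_i*h_i,$$
with $\epsilon_i=\pm1$ and $h_i\in C_c^6$ real and even.

Choose $\alpha_i\in C_c^\infty$ with supports disjoint from each other and from that of $\varphi$, such that $\int\alpha_i^2=\epsilon_i$. Take $\alpha_i$ real and even if $\epsilon_i=1$, and imaginary and odd otherwise. Then $d_0+\sum\alpha_i(u)h_i(v)$ satisfies (2). A rescaling $d\mapsto Ld(L\,\cdot)$ puts its support in $(-1,1)^2$. ∎

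Set $D_\Lambda(k)=\Lambda^{-1}d(k_0/\Lambda,e/\Lambda)$, $D_j=D_{\Lambda_j}$ and $\chi_j=ED_j$.

### 3.2 The tree bound

Write
$$e^{\Delta_\Gamma}U=\int U(\psi+\zeta)\,d\mu_\Gamma(\zeta),\qquad R_\Gamma U=\log\int e^{U(\psi+\zeta)}\,d\mu_\Gamma(\zeta).$$
The derivative $R'_\Gamma(U)O$ is the normalized expectation of $O$ over $\zeta$. A superscript $T$ denotes the same operations at temperature $T$.

The **tree formula** [10] expresses the term of order $p$ in $R_\Gamma U$ as $1/p!$ times a sum over trees on $p$ labeled copies of $U$. Each edge contracts one leg from each of its endpoints with $\Gamma$. Every other leg is either external or contracted in a determinant with entries $m_{ab}\Gamma(x-y)$. Here $a,b$ label the copies. The matrix $m$ is positive semidefinite with unit diagonal, and is averaged over a probability measure.

A covariance has *determinant bound* $\gamma$ if
$$\big|\det\big(\langle v_a,v'_b\rangle\,\Gamma(x_a-y_b)\big)_{a,b\le m}\big|\le\gamma^{2m}$$
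for all vectors $v_a,v'_b$ of norm at most one. Gram's inequality gives $\gamma^2=\int|\Gamma(k)|\,dk$. By Laplace expansion, determinant bounds add when covariances are added.

Call $\Gamma$ *soft* if it is supported in $\Omega$ and $|\Gamma|\le10\sup|\chi_j|/|E|$. Then $\xi_s\Gamma$ has determinant bound $g(\Lambda/N)^{1/2}$, also at temperatures $T\le\Lambda$. The constant $g\ge1$ is independent of $K$.

Call a soft $\Gamma$ *hard* if in addition
$$\int w_\Lambda|(\xi_s\Gamma)^\vee|\le C/\Lambda,\qquad|\partial_{k_0}^2\Gamma|\le C\Lambda^{-3}.$$

**Lemma 4.** Let $r\ge1$ and $r'=r+2g+2$.

**(a)** If $\Gamma$ is soft, then $\|e^{\Delta_\Gamma}U\|_r\le\|U\|_{r+g}$.

**(b)** If $\Gamma$ is hard, then $R_\Gamma$ is analytic on $\|U\|_{r'}<1/C$. There
$$\|R_\Gamma U-e^{\Delta_\Gamma}U\|_r\le C\|U\|_{r'}^2,\qquad\|R'_\Gamma(U)O\|_r\le2\|O\|_{r'},$$
where $O$ is an interaction or an observable. These bounds also hold without weights and at $T\le\Lambda$.

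**(c)** On the same ball,
$$\|R^T_\Gamma U-R_\Gamma U\|_r^\circ\le C(T/\Lambda)^{1+\eta}\|U\|_{r'}.$$
The analogous bound holds for $R'_\Gamma(U)O$, with $\|O\|_{r'}$ on the right.

*Proof.* Write $\zeta$ as a sum of independent fields with covariances $\xi_s\Gamma$. Once all legs have been assigned sectors, we may use any representatives of the vertices.

A tree line costs $C/\Lambda$ and contracts two sector indices. A determinant leg costs $g\Lambda^{1/2}$ and tests its index against the constant unit vector $N^{-1/2}$. Both $w_\Lambda$ and $[\,\cdot\,]$ are submultiplicative along a tree. The powers of $\Lambda$ cancel against those in the norms. With a single vertex, this proves (a).

There are $(p-2)!/\prod(d_a-1)!$ trees with degrees $d_a$. A vertex with $n$ legs and degree $d$ has $d!\binom nd$ choices of tree legs. Since
$$\sum_dd\binom nd(r+2g)^{n-d}\le r'^{\,n},$$
the term of order $p$ is a multilinear map of norm at most $C^{p-1}$. This proves (b) at $T=0$.

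At $T>0$, unwrap the time integrals along the tree. The tree lines become those at $T=0$, and only the determinant entries remain antiperiodized. So (b) holds there too.

For (c), first consider configurations of time diameter above $1/(2T)$. On these, $1\le(2T/\Lambda)^{1+\eta}w_\Lambda$, which gives the bound.

On the remaining configurations, two integrations by parts in $k_0$ show that antiperiodization changes each entry by at most $C(\Lambda/N)(T/\Lambda)^2$. Interpolate linearly between the two covariances, which preserves the Gram bound, and differentiate the determinant. A determinant of size $m$ produces $m^2\le4^m$ terms. This replaces $g$ by $2g$, which $r'$ allows. ∎

**The ultraviolet step.** Put $C^{\rm uv}=\Theta/E-D_0$. Pedra and Salmhofer [11, Theorem 2.4] show that $\Theta(\mathbf k)/(ik_0-1)$ has determinant bound $2(\int\Theta)^{1/2}$, uniformly in $T$. The case $T=0$ follows by a limit.

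The difference $C^{\rm uv}-\Theta/(ik_0-1)$ is $O((1+|k_0|)^{-2})$, together with the derivatives used in (1). So $C^{\rm uv}$ has a finite determinant bound, is integrable against $w_1$, and is $O(|x_0|^{-2})$. Lemma 4 therefore holds for $C^{\rm uv}$ in the corresponding norms without sectors.

### 3.3 The Wick-ordered flow

Fix $h=10g+10$. Let $D^t=D_{\Lambda e^{-t}}$ for $0\le t\le2\log K$. By (1), $D^0-D^t$ is hard, and $\xi_s\dot D^t$ has weighted $L^1$ norm at most $C/\Lambda$. For small $\|W\|_h$, set
$$W(t)=e^{\Delta_{D^t}}R_{D^0-D^t}\,e^{-\Delta_{D^0}}W.$$
Lemma 4 gives $\|W(t)-W\|_{g+2}\le C\|W\|_h^2$.

Let $\Delta^{12}_\Gamma$ contract one leg from each of two factors. Differentiation gives the equation of [8]:
$$\dot W=-\tfrac12\,e^{\Delta^{12}_{D^t}}\Delta^{12}_{\dot D^t}(W\otimes W)=\sum_{\ell\ge1}Q_\ell(W,W).\tag{3}$$
In $Q_\ell$, two vertices are joined by one line $\dot D^t$ and $\ell-1$ lines $D^t$.

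**Lemma 5.** As bilinear maps from $\|\cdot\|_{g+2}$ to $\|\cdot\|_1$, the maps $Q_1,Q_2$ have norm at most $C$. The map $Q_{\ge3}=\sum_{\ell\ge3}Q_\ell$ has norm at most $C\Lambda^{1/4}$.

*Proof.* Use $\dot D^t$ as the tree line. Each further explicit line is at most $g^2\Lambda/N$ pointwise, so it costs $C/N$ in the norm. For $Q_2$, use
$$N^{-1}\sum_{s_1,s_2}A(s_1,s_2)B(s_1,s_2)\le[A][B].$$
For $Q_{\ge3}$, write $e^\Delta-1-\Delta=\int_0^1(1-u)\Delta^2e^{u\Delta}\,du$, and bound $e^{u\Delta}$ by Gram's inequality. After testing all other indices, three explicit lines remain. They give
$$N^{-2}\sum_{s_1,s_2,s_3}A(s)B(s)\le N^{-2}N^{3/2}[A][B]=\Lambda^{1/4}[A][B].\qquad∎$$

### 3.4 Field renormalization

For a function $z(\mathbf k)$ with $\|z\|<1/C$, put
$$\Gamma_z=\frac{D_j}{1+z\chi_j}-\frac{D_{j+1}}{1+z}=\frac{D_j-D_{j+1}}{1+z}+\frac{zD_j(1-\chi_j)}{(1+z)(1+z\chi_j)}.$$
By (1), this covariance is hard and analytic in $z$. Let $\mathcal S_z$ multiply every leg by $(1+z)^{-1/2}$, and define
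$$\mathcal R_zW=e^{\Delta_{D_{j+1}}}\mathcal S_zR_{\Gamma_z}e^{-\Delta_{D_j}}W.$$
Then $\mathcal R_0W=W(2\log K)$. The operator $\mathcal S_z$ costs at most a factor $2$ in the radius. Lemma 4 and Cauchy's estimate in $z$ give
$$\|\mathcal R_zW-\mathcal R_0W\|_1\le C\|z\|\,\|W\|_h.\tag{4}$$

## 4. The induction

After $K$, choose $a>0$ small and then $\varepsilon_0>0$ small. In this section no constant depends on $a$ or $\varepsilon_0$. Put
$$\varepsilon=\varepsilon_0/\Pi(T_*),\qquad\tau_0=c_0\Lambda_0,\qquad J_*=\sup\{j:c_0\Lambda_j\ge T_*\}.$$
Assume $\|V\|<a^3\varepsilon$.

### 4.1 Definition of the flow

Our unknown is a sequence $\beta=(\beta_i(\mathbf k))_{-1\le i<J_*}$ in the ball
$$\|\beta_i\|_i\le a\varepsilon\Lambda_i^{1+\delta}.\tag{5}$$
For $i=-1$ we use $\Lambda_{-1}=1$ and the norm without sectors. Put
$$b_i=\varphi(e/\Lambda_{i+1})\beta_i,\qquad\kappa_j=-\sum_{j\le i<J_*}b_i.$$

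Decompose $b_i=\sum_s\xi_sb_i$. A sector of scale $j\le i$ meets $O(N_i/N_j)$ of these pieces. On kernels local in time, $w_{\Lambda_j}\le(\Lambda_j/\Lambda_i)^\eta w_{\Lambda_i}$. Therefore
$$\|\kappa_j\|_j\le Ca\varepsilon\sum_{i\ge j}\Lambda_i^{1+\delta}(\Lambda_j/\Lambda_i)^{1/2+\eta}\le Ca\varepsilon\Lambda_j^{1+\delta}.\tag{6}$$

We define interactions $W_j$ on $\Omega_j$, with four-leg kernels $F_j$ and two-leg kernels $\kappa_j+\rho_j$, where $\rho_j(0,\mathbf k)=0$. Two-leg kernels are scalar by spin invariance. At the first step, $j=-1$, put
$$W'=e^{\Delta_{D_0}}R_{C^{\rm uv}}(V+\bar\psi\kappa_{-1}\psi).$$
At a step $j\ge0$, put
$$z_j=i\,\partial_{k_0}\rho_j(0,\cdot),\qquad W_j^\flat=W_j+\bar\psi z_jE\psi,\qquad W'=\mathcal R_{z_j}W_j^\flat.$$
In both cases let $\sigma'$ be the two-leg kernel of $W'$, and set
$$\rho_{j+1}=\sigma'-\sigma'(0,\cdot),\qquad\tilde\beta_j=\sigma'(0,\cdot)-\kappa_j.$$
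Let $W_{j+1}$ be $W'$ restricted to $\Omega_{j+1}$, with $\sigma'$ replaced by $\kappa_{j+1}+\rho_{j+1}$. If $\tilde\beta=\beta$, this replacement changes nothing.

Order the legs of a quartic kernel as $\bar\psi\psi\bar\psi\psi$. Define $|F|^\sharp$ like $|F|$, but with the weight $(1+|x_3-x_4|)^\delta$. Put
$$m(F)=\max_{s_1,s_2}\frac1N\sum_{s_3,s_4}|F|^\sharp(s_1,s_2,s_3,s_4).$$
We have $|F|^\sharp\le\Lambda^{-\delta}|F|$. By Lemma 1(i), $m_{j+1}(F)\le C_0m_j(F)$.

**Proposition 6.** For all finite $j$ with $0\le j\le J_*$,
$$\|W_j\|_{j,h}\le\varepsilon,\qquad\|\rho_j\|_j\le a^2\varepsilon\Lambda_j^{1+\delta},\qquad m_j(F_j)\le\varepsilon\Lambda_j^{-\delta/8}.\tag{7}$$
Moreover, $\tilde\beta$ satisfies (5) with $a/4$ in place of $a$.

In the first step, $W'=\bar\psi\kappa_{-1}\psi+O(a^3\varepsilon+\varepsilon^2)$ at any fixed radius. This gives (7) for $j=0$, the bound on $\tilde\beta_{-1}$, and $\max|F_0|\le Ca^3\varepsilon$.

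For the rest of the proof, assume (7) up to scale $j<J_*$. We apply (3) with initial value $W_j^\flat$.

### 4.2 Two legs

The first time moment gives $\|z_j\|\le a^2\varepsilon\Lambda^\delta$. The two-leg kernel of $W_j^\flat$ is
$$\sigma^\flat=\kappa_j-z_je+\rho^\flat,\qquad\rho^\flat=\rho_j-k_0\,\partial_{k_0}\rho_j(0,\cdot).$$
Thus $\|\sigma^\flat\|\le\varepsilon\Lambda^{1+\delta}$ and $\|W_j^\flat\|_h\le2\varepsilon$.

Every two-leg term of $Q_1$ or $Q_2$ contains a two-leg vertex. Hence Lemma 5 gives
$$\|\dot\sigma(t)\|\le C\varepsilon\|\sigma(t)\|+C\varepsilon^2\Lambda^{5/4}.$$
By Gronwall's inequality and (4),
$$\|\sigma(t)-\sigma^\flat\|+\|\sigma'-\sigma^\flat\|\le C\varepsilon^2\Lambda^{1+\delta}.\tag{8}$$
It follows that $\|\tilde\beta_j\|\le C(a^2\varepsilon+\varepsilon^2)\Lambda^{1+\delta}\le\frac14a\varepsilon\Lambda^{1+\delta}$.

As a function of $k_0$, the Taylor remainder $e^{ik_0x_0}-1-ik_0x_0$ has scale-$(j+1)$ norm at most $C_0(\Lambda_{j+1}|x_0|)^{1+\eta}$. For $\Lambda_{j+1}|x_0|\le1$ this follows from its derivatives as in (1). Otherwise estimate its three terms separately.

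Integrating against a representative of $\rho_j$, we get $\|\rho^\flat\|_{j+1}\le C_0K^{-2(1+\eta)}\|\rho_j\|_j$. Since $\delta<\eta$ and $K$ is large, this and (8) prove the bound on $\rho_{j+1}$.

### 4.3 Four legs

Let $F=F(t)$ be the quartic kernel, so that $\max|F|\le3\varepsilon$. Every quartic term of $Q_1$ and $Q_2$ contains a two-leg vertex, except $Q_2(F,F)$. By (8) and Lemma 5,
$$\dot F=P+B+B^\times+O(\varepsilon^2\Lambda^\delta),\tag{9}$$
with the error measured in $\max|\cdot|$. The correction (4) has the same size.

Here $P$ is the particle–particle bubble, $B$ is a particle–hole bubble, and $B^\times$ is $-B$ with legs 2 and 4 exchanged. Write $F(k,p,q)$ for the kernel at momenta $(k+q,k,p,p+q)$. Up to a numerical factor and spin sums,
$$B(k,k',q)=\int F(k,p,q)\,L(p,q)\,F(p,k',q)\,dp,\qquad L=\partial_t\big[D^t(p)D^t(p+q)\big].$$
As in Lemma 5,
$$|B|(s_1,\dots,s_4)\le\frac CN\sum_{s_5,s_6}|F|(s_1,s_2,s_5,s_6)\,|F|(s_6,s_5,s_3,s_4).\tag{10}$$
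Analogous bounds hold for $P$ and $B^\times$.

**The bound on $m$.** Inequality (10) remains true with $\sharp$ on $B$ and on the second factor. Hence $m(B)\le C\varepsilon\,m(F)$.

Let $n(s,s')$ count the pairs that complete $(s,s')$ to an admissible quadruple. Then
$$|P|\le C\varepsilon^2n(s_1,s_3)/N,\qquad|B^\times|\le C\varepsilon^2n(s_1,s_4)/N.$$
Lemma 1(ii) gives $\sum_{s'}n(s,s')\le C_0N^{3/2}$. For fixed $s_1,s_2$, the sectors $s_3,s_4$ determine each other up to $O(1)$ choices. Consequently
$$m(P)+m(B^\times)\le C\varepsilon^2\Lambda^{-\delta}N^{-1/2}\le C\varepsilon^2.$$
The errors in (9) and (4) also have $m\le C\varepsilon^2$. Gronwall's inequality gives
$$m(F(t))\le3\varepsilon\Lambda^{-\delta/8},\tag{11}$$
and the same bound for the quartic kernel of $W'$. Choosing $K^{\delta/4}\ge3C_0$ proves the bound on $m_{j+1}(F_{j+1})$.

**The static bubble.** Define $|B|^{\rm st}$ like $|B|$, but without weight and with agreement required only at zero external frequencies. We claim
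$$\max|B|^{\rm st}\le C\varepsilon^2\Lambda^{\delta/24}.\tag{12}$$
In the first alternative of Lemma 1(iii), this follows from (10). So assume that all contributing pairs $(s_5,s_6)$ are within distance $C_0/N$. For $q=(0,\mathbf q)$ and $x\in\mathbb R^3$, put
$$I_x(\mathbf q)=\int e^{ipx}\,\xi_{s_5}(p)\,\xi_{s_6}(p+q)\,L(p,q)\,dp.$$
We first show that
$$\|\check I_x\|_{L^1(\mathbb R^2)}\le CN^{-1-\delta}(1+|x|)^\delta.\tag{13}$$

Each of the two terms of $I_x$ is a superposition of translates of a modulated $\xi\dot D^t$, with total mass $\int|\xi D^t|\le C\Lambda/N$. Thus $\|\check I_x\|_1\le C/N$, which settles $|x|\ge N$. For $|x|\le N$, the same observation shows that $I_x$ has bounded support and $C^2$ norm at most $C/N$ in sector coordinates.

To estimate $I_0$, use the variables $(u,v,\vartheta)$ with $(p_0,e(\mathbf p))=\Lambda e^{-t}(u,v)$. Since $|\mathbf q|=O(1/N)$, the quantity
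$$y=\frac{e(\mathbf p+\mathbf q)}{\Lambda e^{-t}}-v$$
satisfies $\partial_vy=O(1/N)$. The normalized Jacobian and $\xi_{s_6}(p+q)$ also vary by $O(1/N)$ with $v$.

Freeze these three quantities at $v=0$. The $(u,v)$-integral then vanishes, by the scale derivative of (2), which extends to $y=0$ by continuity.

The error made by freezing is $O(N^{-1/3})$. To see this, use $|\partial_vd|\le Cu^{-2}$ for $|u|\ge N^{-1/2}$, and $|d|\le C/|iu-v|$ on the remaining strip. The range of $\vartheta$ has length $O(1/N)$, and $e^{ipx}$ varies by $O(|x|/N)$ on a sector. So
$$\sup|I_x|\le CN^{-1}\big(N^{-1/3}+|x|/N\big).$$
Apply the two-dimensional inequality $\|\check f\|_1\le C\|f\|_2^{1/2}\|f\|_{H^2}^{1/2}$ in sector coordinates. Since $\delta\le\frac16$, this proves (13).

Now call $(s_5,s_6)$ *good* if both vertices have $\sharp$-norm at most $\varepsilon\Lambda^{-\delta/6}$, with the weight on their internal pair of legs. By (11) and symmetry under exchange of the two pairs of legs, at most $6N\Lambda^{\delta/24}$ pairs are not good. By (10), they contribute at most $C\varepsilon^2\Lambda^{\delta/24}$.

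For a good pair, insert the $\sharp$-representatives. The two vertices depend on $p$ only through factors $e^{ipx}$ and $e^{ipx'}$, where $x,x'$ are the separations of their internal legs. Apply (13) to $I_{x+x'}$. The $O(N)$ good pairs contribute at most $C\varepsilon^2\Lambda^{-\delta/3}\Lambda^{\delta/2}$. This proves (12).

**Passing to later scales.** Let $B_i$ be a particle–hole bubble produced at step $i<n$. We claim
$$\max|B_i|_n\le C\varepsilon^2\big(\Lambda_i^{\delta/24}+(\Lambda_n/\Lambda_i)^\eta\big).\tag{14}$$

Fix four sectors of scale $n$. Multiply each leg of $B_i$ by a smooth cutoff that equals $1$ on its ancestor of scale $i+1$ and is supported in its ancestor of scale $i$. The resulting kernel $\mu$ satisfies $\int w_{\Lambda_i}|\mu|\le C\varepsilon^2$.

Let $\mu^0$ be the image of $\mu$ under setting all times equal. By (12), $\int|\mu^0|\le C\varepsilon^2\Lambda_i^{\delta/24}$. At equal times, $w_{\Lambda_n}\le1+(\Lambda_n/\Lambda_i)^\eta w_{\Lambda_i}$. So $\mu^0$ obeys (14).

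If the times have diameter $\ell$, the function $\exp(i\sum\pm k_{a,0}x_{a,0})-1$ has scale-$n$ norm at most $C\Lambda_n\ell(1+\Lambda_n\ell)^\eta$. Hence $\mu-\mu^0$ has scale-$n$ norm at most $C\varepsilon^2\Lambda_n/\Lambda_i$. This proves (14).

**The particle–particle bubble.** Fix four sectors of scale $n=j+1$. Choose $\mathbf k_1,\mathbf k_3\in\mathcal F$ in $s_1,s_3$, and put $\mathbf q=\mathbf k_1+\mathbf k_3$. Counting the internal sectors at step $i$ gives
$$|P_i|_n(s)\le C\varepsilon^2\operatorname{length}\{\mathbf k\in\mathcal F:\operatorname{dist}(\mathbf q-\mathbf k,\mathcal F)\le C_0/N_i\}.$$
The same $\mathbf q$ serves for all $i<n$. So the sum over $i$ is at most $C\varepsilon^2\Pi(\Lambda_n)\le C\varepsilon^2\Pi(T_*)$.

### 4.4 Closing the induction

Integrate (9) and sum over all steps, using (4) and (14). We obtain
$$\max|F_{j+1}|_{j+1}\le Ca^3\varepsilon+C\varepsilon^2\Pi(T_*)=C(a^3+\varepsilon_0)\varepsilon.$$
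By Lemma 1(ii), the quartic part of $W_{j+1}$ has norm at most $\varepsilon/4$. So does the quadratic part, by (6) and Section 4.2. Finally $\|W'\|_{j,1}\le3\varepsilon$, so for large $K$ Lemma 2 bounds the part with at least six legs by $\varepsilon/4$. This proves Proposition 6. ∎

The map $\beta\mapsto\tilde\beta$ is analytic and sends the ball (5) into the ball of one quarter the radius. By Cauchy's estimate, it is a contraction on the ball of half the radius. Its fixed point is analytic in $V$ and vanishes at $V=0$.

We take this fixed point and set $\delta e=-\kappa_{-1}$. All the operations preserve reality, so $\delta e$ is real for real $V$.

## 5. Proof of Theorem 1(a) and (b)

Let $J$ be the largest index with $\tau\le c_0\Lambda_J$. Put
$$\theta=1-\nu(k_0/\tau,e/\tau),\qquad Z_j=\prod_{i<j}(1+z_i),\qquad G_j=\frac{D_jZ_j\theta}{1+(Z_j-1)\theta}.$$
Since $\|Z_J-1\|_J\le C\varepsilon$, the covariance $G_J$ is hard. Moreover
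$$C_\tau=C^{\rm uv}+G_0,\qquad\frac{G_j}{1+z_jEG_j}=\Gamma_{z_j}+\frac{G_{j+1}}{1+z_j}\quad(j<J).\tag{15}$$
The second identity is checked separately where $\theta=1$ and where $\chi_j=\chi_{j+1}=1$.

Let $U_j=e^{-\Delta_{D_j}}W_j$ and $U_j^\flat=U_j+\bar\psi z_jE\psi$. Then $U_{j+1}=\mathcal S_{z_j}R_{\Gamma_{z_j}}U_j^\flat$ on $\Omega_{j+1}$. Define observables by
$$O_0=R'_{C^{\rm uv}}(V-\bar\psi\,\delta e\,\psi)\big(\psi(y_1)\cdots\psi(y_n)\big),\qquad O_{j+1}=\mathcal S_{z_j}R'_{\Gamma_{z_j}}(U_j^\flat)O_j,$$
where each $\psi(y_a)$ may be barred. By (15) and Gaussian convolution, $S_{0,\tau}$ is the expectation of $O_j$ in $e^{U_j}d\mu_{G_j}$, as a formal series, for every $j\le J$.

Write $O_j=o_j+\tilde O_j$, where $o_j$ is the constant term. Neither part depends on $\tau$. By Lemmas 2 and 4, one step multiplies $\|\tilde O_j\|_{j,h}$ by at most $C_0/K\le K^{-2/3}$. Therefore
$$\|\tilde O_j\|^\circ+|o_{j+1}-o_j|\le C^n\Lambda_j^{1/3},\qquad\|\tilde O_j\|\le C^nw_1(y)\Lambda_j^{1/3}.$$
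Integrating with $G_J$ gives $|S_{0,\tau}-o_J|\le C^n\Lambda_J^{1/3}$. All the maps involved are analytic. So $S=\lim o_j$ has the properties claimed at $T=0$.

The function $A_\tau$ is the quartic kernel of $R_{G_J}U_J$, multiplied by $Z_J^{1/2}$ on each leg. There are no further external-leg corrections, since all the covariances vanish at the external momenta. Hence $|A_\tau|\le C\varepsilon$, and Schwarz's lemma gives $|A_\tau|\le Ca^{-3}\|V\|$.

At $0<T\le\tau$, use the same $\delta e$ and the same $z_j$, since (15) holds pointwise. Define $U_j^T$ and $O_j^T$ by the same recursions with $R^T$ in place of $R$. Put $u_j=\|U_j^T-U_j\|^\circ_{j,h-g}$. Then $u_0\le C\varepsilon T^{1+\eta}$. As long as $u_j$ is small, Lemmas 2 and 4 give
$$u_{j+1}\le C_0K^2u_j+C\varepsilon(T/\Lambda_j)^{1+\eta}.$$
Take $K^{2\eta}\ge2C_0$. By induction, $u_j\le C\varepsilon(T/\Lambda_j)^{1+\eta}\le C\varepsilon$ for all $j\le J$. So the bounds on observables hold at temperature $T$ as well. This proves (a).

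Finally subtract the two recursions for observables. The difference of the nonconstant parts is multiplied by at most $C_0/K$ at each step. By Lemma 4(c) and Cauchy's estimate in $U$, its source has unweighted norm at most
$$C\big(u_j+(T/\Lambda_j)^{1+\eta}\big)\|\tilde O_j\|\le C^nw_1(y)\,\Lambda_j^{1/3}(T/\Lambda_j)^{1+\eta}.$$
Summing over $j\le J$ and including the last integration gives $|S_{T,\tau}-S_{0,\tau}|\le C^nw_1(y)\tau^{1/3}$. This proves (b). ∎

## 6. Proof of Theorem 1(c)

Fix $k$ with $E(k)\ne0$. Suppose first that there is an index $j\le J$ with $|k_0|,|e(\mathbf k)|<c_0\Lambda_j$, and take the largest one. All earlier fluctuation covariances vanish near $k$. Hence
$$\hat S_{0,\tau}(k)=Z_j^{-1}\big(G_j+G_j^2\Sigma\big)(k),\tag{16}$$
where $\Sigma$ is the two-leg kernel of $R_{G_j}U_j$.

Let $\phi$ consist of plane waves of momentum $k$ in $\psi_\uparrow$ and $\bar\psi_\uparrow$, each with a Grassmann amplitude. Write
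$$W_j(\psi+\phi)-W_j(\psi)=X_j^1+X_j^2,$$
according to the degree in these amplitudes. Continue the flow by
$$X_{i+1}=\mathcal R_{z_i}(W_i^\flat+X_i)-\mathcal R_{z_i}W_i^\flat,$$
and finish by undoing the Wick ordering and integrating with $G_J$. Then $\Sigma(k)$ is the final constant term of $X^2$, per unit volume.

The absolute values of these kernels are translation invariant. Lemmas 2, 4 and 5 therefore apply with the same proofs, the constant term carrying the factor $\Lambda^{-2}$. We measure $X$ at radius $h-1$, for which our choice of $h$ leaves room. Initially $\|X_j^p\|\le C\varepsilon\Lambda_j^{-p/2}$.

The one-leg term of $X^1$ disappears after two steps, because $k\notin\Omega_{j+2}$. From then on, Lemma 2 shows that $X^1$ grows by at most $C_0K^{3/2}$ per step. The nonconstant part of $X^2$ grows by at most $C_0K^2$, with a source $C\|X^1\|^2$. So the nonconstant parts satisfy
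$$\|X_i^p\|\le C\varepsilon Y_i^p,\qquad Y_i=\Lambda_j^{-1/2}(\Lambda_j/\Lambda_i)^{7/8}.$$

The one-leg and constant terms both start from the two-leg kernel of $W_j$, which is $O(\varepsilon\Lambda_j^{1+\delta})$. Their increments gain a factor $\Lambda_i^\delta$, as we now check. For $Q_{\ge3}$ this is Lemma 5, and for field renormalization it is (4).

A one-leg term of $Q_1$ or $Q_2$ contains the two-leg kernel of $W$. So the one-leg term of $X^1$ has norm at most $C\varepsilon\Lambda_j^\delta Y_j$ while it is present. A constant term of $Q_1$ or $Q_2$ contains either the two-leg kernel of $W$ or two one-leg terms of $X^1$.

Step $i$ therefore changes the constant term by at most
$$C\varepsilon\Lambda_i^{2+\delta}Y_i^2=C\varepsilon\Lambda_j^{3/4}\Lambda_i^{1/4+\delta}.$$
The last integration changes it by at most $C\varepsilon\Lambda_j^{3/4}\Lambda_J^{1/4}$. Thus $|\Sigma(k)|\le C\varepsilon\Lambda_j$. As $\tau\to0$, $\Sigma(k)$ converges locally uniformly to a limit of size $O(\varepsilon\Lambda_j^{1+\delta})$.

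If no such index $j$ exists, insert the plane waves before the ultraviolet step. The same argument gives $\hat S_{0,\tau}=C_\tau+C_\tau^2\Sigma$, with $\Sigma$ bounded and convergent.

In all cases,
$$|\hat S_{0,\tau}-C_\tau|\le\frac C{|E|(1+|E|)}\qquad\text{on }\operatorname{supp}\Theta.$$
This bound is integrable. So the pointwise limit is the Fourier transform of the limiting two-point function, and it is continuous where $E\ne0$.

On $\mathcal F$, put $Z=\prod_{i\ge0}(1+z_i)$. The spatial weight gives
$$|z_i(\mathbf k)-z_i(\pi\mathbf k)|\le C\varepsilon\Lambda_i^\delta(\Lambda_j/\Lambda_i)^\eta\qquad(i<j).$$
Hence $Z_j(\mathbf k)=Z(\pi\mathbf k)+O(\Lambda_j^\delta)$. In the limit $\tau\to0$ we have $\Lambda_j\asymp|E(k)|$ and $G_j(k)=1/E(k)$. So (16) gives the stated pole.

The momentum distribution is $n(\mathbf k)=\lim_{t\downarrow0}\int e^{ik_0t}\hat S(k)\,dk_0/2\pi$. By dominated convergence, it is continuous off $\mathcal F$. Near $\mathcal F$, the range $|k_0|\ge1$ and the remainder $O(|k_0|^{\delta-1})$ contribute continuous functions. The pole contributes
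$$-\frac{\arctan(1/e(\mathbf k))}{\pi\,Z(\pi\mathbf k)},$$
whose jump is $1/Z$. ∎

## 7. The asymmetry condition

### 7.1 Proof of Theorem 2

For $q=(0,\mathbf q)$, put
$$\mathsf P(\mathbf q)=\int C_\tau(p)C_\tau(q-p)\,dp,\qquad\mathsf H(\mathbf q)=\int C_\tau(p)C_\tau(p+q)\,dp.$$
Take incoming and outgoing momenta $\mathbf k,\mathbf k'\in\mathcal F$. Graphs with an insertion on an external leg vanish, since $C_\tau=0$ there. So the counterterm does not enter at second order.

Up to signs and numerical factors, the equal-spin coefficient is $\mathsf H(0)-\mathsf H(\mathbf k-\mathbf k')$. The opposite-spin coefficient is $\mathsf P(\mathbf k+\mathbf k')\pm\mathsf H(\mathbf k-\mathbf k')$.

We have $\mathsf H(0)=O(1)$. Indeed, the density of states is Lipschitz near $e=0$, and $(ip_0-e)^{-2}$ integrates to zero over annuli in the $(p_0,e)$-plane. It therefore suffices to prove
$$\sup_{\mathbf q\in\mathcal F+\mathcal F}|\mathsf P(\mathbf q)|\ge c\,\Pi(\tau)-C.$$

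By Cauchy–Schwarz, the range $|p_0|\le\tau$ contributes $O\big(\tau\int(\tau^2+e^2)^{-1}d\mathbf p\big)=O(1)$ to $\mathsf P$. On the remaining range the infrared cutoff is absent. With $e'=e(\mathbf q-\mathbf p)$, the frequency integral is
$$\int_{|p_0|\ge\tau}\frac{p_0^2+ee'}{(p_0^2+e^2)(p_0^2+e'^2)}\,dp_0.$$
If $ee'>0$, this is at least $c/(\tau+|e|+|e'|)$. If $ee'<0$, it is nonnegative, because the integral over $\mathbb R$ vanishes and the integrand is negative only on an interval about $0$.

Choose $\mathbf q$ attaining the supremum in $\Pi(\tau)$ to within $1$. For $\mathbf k\in\mathcal F$, let $\mathbf k^*\in\mathcal F$ be nearest to $\mathbf q-\mathbf k$, at distance $r(\mathbf k)$. Let $\mathbf n$ be the outward normal.

The points where $r$ exceeds a small constant contribute $O(1)$ to $\Pi(\tau)$. By (L), so do those with $\mathbf n(\mathbf k)\cdot\mathbf n(\mathbf k^*)>-\frac12$.

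For each remaining $\mathbf k$, take $\mathbf p=\mathbf k+u\,\mathbf n(\mathbf k)$ with $Cr(\mathbf k)\le u\le c$. Both $\mathbf p$ and $\mathbf q-\mathbf p$ lie outside $\mathcal F$, at distance comparable to $u$. Integrating $c/(\tau+u)$ over $u$ and $\mathbf k$ gives $|\mathsf P(\mathbf q)|\ge c\,\Pi(\tau)-C$.

If no such $\mathbf k$ remains, then $\Pi(\tau)=O(1)$ and there is nothing to prove. Otherwise $\mathbf q/2$ is near the midpoint of a long chord, so it lies inside $\mathcal F$. The curves $\mathcal F$ and $\mathbf q-\mathcal F$ then bound overlapping regions of equal area, so they intersect. Hence $\mathbf q\in\mathcal F+\mathcal F$. ∎

### 7.2 Comparison with strong asymmetry

Let
$$\omega(r)=\sup_{\mathbf q}\operatorname{length}\{\mathbf k\in\mathcal F:\operatorname{dist}(\mathbf q-\mathbf k,\mathcal F)\le r\}.$$
Then $\Pi(0)\le1+\int_0^1\omega(r)\,dr/r$.

For a strongly asymmetric curve, the local graphs of $\mathcal F$ and $\mathbf q-\mathcal F$ differ at every intersection in a derivative of order at most $n_0$. Compactness and the standard sublevel estimate give $\omega(r)\le Cr^{1/n_0}$. Thus $\Pi(0)<\infty$.

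Now take a smooth curve that is asymmetric to finite order except at one antipodal pair. Suppose its graphs over the tangent lines at that pair are $x^2$ and $x^2+f(x)$, where
$$f(x)=\operatorname{sgn}(x)\,e^{-|x|^{-\alpha}}.$$
This curve is not strongly asymmetric.

Near that pair, the graphs of $\mathcal F$ and $\mathbf q-\mathcal F$ differ by a translate of $f$ plus an affine function. For small $x$ with $|x|\ge\rho$ we have $|f''(x)|\ge e^{-\rho^{-\alpha}}$. Taking $\rho=(\frac12\log\frac1r)^{-1/\alpha}$ gives $\omega(r)\le C(\log\frac1r)^{-1/\alpha}$.

So $\Pi(0)<\infty$ when $\alpha<1$, and Theorem 1 gives a Fermi liquid at zero temperature. When $\alpha\ge1$, take $\mathbf q$ to be the sum of the antipodal pair. The integral defining $\Pi(0)$ then diverges like $\int|x|^{-\alpha}dx$, and Theorem 2 applies.
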